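\documentclass[10pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[marginratio={1:1,1:1},totalwidth=400pt,totalheight=600pt]{geometry}
\usepackage{microtype}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mah}{\mathrm{m}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\SL}{SL}
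\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Dir}{Dir}

\title[The Haagerup property for $B_4$]{Artin's representation and the Haagerup~property for the braid~group on four strands}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
A countable group has the Haagerup property if it acts properly by affine isometries on a Hilbert space. We prove that the braid group $B_4$ has this property. Hence so do $\Aut\F_2$, the mapping class group of the five-punctured sphere, and every extension with kernel $\F_2$ of a group with the Haagerup property. The proof twists Artin's representation of $B_3$ on $\F_3$ by a matrix-valued cocycle depending on two circle parameters, and uses Mahler measures to estimate the resulting conditionally negative definite function.
\end{abstract}

\maketitle

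\section{Introduction}

Haagerup \cite{Haagerup} showed that word length on a free group is conditionally negative definite. Groups that carry a proper function of this kind are said to have the Haagerup property, and we refer to \cite{CCJJV} for its role in operator algebras, ergodic theory, and geometry. It is a long-standing problem whether the braid groups $B_n$ have the property, see \cite[Chapter~7]{CCJJV}. They do for $n\leq 3$, since $B_3$ is virtually $\F_2\times\Z$. To our knowledge no case with $n\geq 4$ has been decided. In this paper we show that $B_4$ has the Haagerup property. This also settles the problem for $\Aut\F_2$ and for the mapping class group of the five-punctured sphere. We do not treat $n\geq 5$.

The standard methods do not reach $B_4$. No subgroup of finite index is cocompactly cubulated \cite{Haettel,HJP}. Pure braid groups are iterated semidirect products of free groups, but the Haagerup property does not pass to semidirect products, as $\Z^2\rtimes\SL_2(\Z)$ shows. Some weaker properties are known for all $n$: the Baum--Connes conjecture holds for $B_n$ \cite{Schick}, and mapping class groups admit proper uniformly Lipschitz affine actions on $\ell^1$ \cite{DM}.

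Our argument resembles the approach that Omland \cite{Omland} used to study simplicity of $C^*$-algebras associated to braid groups. He splits off a free normal subgroup by means of Artin's representation, deforms the action by a cocycle with parameters in the circle, and then reduces the question to a condition relative to the free subgroup. We use the same splitting for $\F_3\rtimes B_3$. Our cocycle takes values in $\PGL_2$ rather than in $\T$, and $B_3$ moves its parameters by affine maps of the torus $\T^2$. Averaging over the torus gives a conditionally negative definite function $\psi$. This function is not proper on $\F_3$, but we can determine exactly the directions in which it stays bounded. A sphere with five punctures provides five free normal subgroups, and we show that a direction missed by one of them is detected by another.

Several ingredients come from earlier work. The representations of $\F_3$ that we use form the compact part of the Cayley cubic. They have been studied in \cite{BG,Yang} (see also \cite{DT}), and it is known that the mapping class group acts on them through linear maps of a torus \cite{CL}. Transferring the Haagerup property along a cocycle is an idea found in \cite{Jolissaint}, and properness is obtained from arithmetic in the theorem of Guentner, Higson, and Weinberger on subgroups of $\GL_2$ over a field \cite{GHW}. Our two lower bounds for $\psi$ use Herman's subharmonicity argument \cite{Herman} and the proof of Cantor's rationality theorem \cite{Cantor}.

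Section~\ref{sec:braids} fixes the notation for braids and mapping classes, and Section~\ref{sec:prelims} collects the analytic background. In Section~\ref{sec:twisted} we construct the cocycle and state the main theorems. The directions in which $\psi$ is bounded are found in Section~\ref{sec:mahler}, and the Haagerup property is deduced in Section~\ref{sec:points}. Section~\ref{sec:related} lists consequences for related groups.

\section{Artin's representation and the five-punctured sphere}\label{sec:braids}

Let $F=\F_3=\langle x_1,x_2,x_3\rangle$, and let $s_1,s_2$ be the standard generators of $B_3$. With the conventions of \cite{Omland}, Artin's representation $\alpha\colon B_3\to\Aut F$ is given by
\[
\alpha(s_i)(x_i)=x_{i+1},\qquad \alpha(s_i)(x_{i+1})=x_{i+1}^{-1}x_ix_{i+1},
\]
with the remaining generator fixed. Put
\[
G=F\rtimes_\alpha B_3\qquad\text{and}\qquad\Gamma=F\rtimes_\alpha\langle s_1^2,s_2^2\rangle .
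\]
The group $G$ has index four in $B_4$ and contains the pure braid group $P_4=F\rtimes_\alpha P_3$. The group $\langle s_1^2,s_2^2\rangle$ is free of rank two and complements the center of $P_3$. Thus $\Gamma/F\simeq\F_2$ and $P_4\simeq\Gamma\times\Z$.

We also need the topological description of these groups, for which we refer to \cite[Chapters~4 and~9]{FM}. Let $\Mod$ be the mapping class group of a sphere with marked points $p_0,\dotsc,p_4$. Then $\Gamma$ is the normal subgroup of finite index that fixes each marked point. Let $\Sigma_j$ be the sphere with the four marked points other than $p_j$ removed. Pushing $p_j$ along loops identifies $\pi_1(\Sigma_j,p_j)$ with a normal subgroup $\Pi_j$ of $\Gamma$, and $\Mod$ permutes these five subgroups transitively by conjugation. We have $\Pi_0=F$, and $s_1,s_2$ act on $F$ as conjugation by half twists.

By an \emph{arc} we mean the isotopy class of a simple arc that joins two distinct marked points and avoids the others. Let $t_\delta$ be the Dehn twist about the boundary of a neighborhood of an arc $\delta$. If $\delta$ joins $p_j$ to $p_l$, then $t_\delta$ lies in $\Pi_j$, where it is the loop that follows $\delta$, circles $p_l$, and returns. Set
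\[
x_4=(x_1x_2x_3)^{-1}.
\]
With a suitable choice of the direction of twisting, $x_i=t_{\varepsilon_i}$ for arcs $\varepsilon_i$ from $p_0$ to $p_i$ with disjoint interiors. Moreover, $s_1$ is a half twist about an arc $\eta$ from $p_1$ to $p_2$, and $\varepsilon_1,\varepsilon_2,\eta$ bound a triangle with no marked point in its interior.

Finally, set
\[
\gamma=x_1x_2=(x_3x_4)^{-1},\qquad U=\langle x_1,x_2\rangle,\qquad V=\langle x_3,x_4\rangle,\qquad C=\langle\gamma\rangle .
\]
Then $F=U*_CV$. A \emph{normal form} of $g\in F\setminus C$ is a factorization $g=h_1\dotsm h_r$ whose factors lie alternately in $U\setminus C$ and $V\setminus C$. We write $\partial F$ for the boundary of $F$. Its points are the infinite reduced words in any chosen basis. The group $G$ acts on $\partial F$, with $F$ acting by left multiplication and $B_3$ by $\alpha$.

\section{Preliminaries}\label{sec:prelims}

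\subsection{The Haagerup property}

A function $\psi$ on a countable group is \emph{conditionally negative definite} if there is a map $b$ into a Hilbert space such that $\psi(g^{-1}h)=\lVert b(g)-b(h)\rVert^2$ for all $g,h$. It is \emph{proper} if it is unbounded on every infinite set. A group has the \emph{Haagerup property} if it has a proper conditionally negative definite function. The property passes to subgroups, finite direct products, and overgroups of finite index \cite[Chapter~6]{CCJJV}.

For $M\in\PGL_2(\C)$, let $\lVert M\rVert\geq1$ denote the operator norm of a lift with determinant one. Then $2\log\lVert M\rVert$ is the distance by which $M$ moves the standard base point of hyperbolic $3$-space. By \cite{FH}, the hyperbolic metric is a conditionally negative definite kernel.

\subsection{Traces}\label{sec:traces}

Let $\rho\colon F\to\SL_2(K)$ be a representation over a field $K$. For every $f\in F$, the trace of $\rho(f)$ is given by a universal polynomial with integer coefficients in the traces of the images of
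\[
x_1,\quad x_2,\quad x_3,\quad x_1x_2,\quad x_1x_3,\quad x_2x_3,\quad x_1x_2x_3,
\]
see \cite{Horowitz}. Hence two absolutely irreducible representations that agree on these seven traces are conjugate by a unique element of $\PGL_2(K)$.

\subsection{Mahler measures and Hankel determinants}

Integrals over $\T$ and $\T^2$ are taken with respect to Haar probability measure. If $f$ is a nonzero rational function of one or two variables, then $\log\lvert f\rvert$ is integrable, and its integral is the \emph{Mahler measure} $\mah(f)$. For a Laurent polynomial $f$ in one variable, Jensen's formula gives $\mah(f)\geq\log\lvert a\rvert$, where $a$ is either the highest or the lowest nonzero coefficient. Set
\[
R=\Z[y,y^{-1},(y^2-1)^{-1}].
\]
Since $\mah(y\pm1)=0$, we have
\begin{equation}\label{eq:mahler}
\mah(f)\geq 0\quad\text{for all nonzero }f\in R.
\end{equation}

For a power series $\xi=\sum_{i\geq0}\xi_ix^i$, let $\mathsf H_n(\xi)$ be the Hankel matrix $(\xi_{i+j+1})_{0\leq i,j<n}$ and let $D_n(\xi)$ be its determinant. Kronecker's criterion says that a power series over a field is rational if and only if $D_n(\xi)=0$ for all large $n$ (see \cite[Chapter~I]{Salem}). The next lemma is due to Cantor \cite{Cantor}. We include the proof because we need the uniform bound.

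\begin{lemma}\label{lem:hankel}
Let $p,q$ be holomorphic on the unit disc and bounded by $1$, with $q(0)\neq0$. Then $\lvert D_n(p/q)\rvert^{1/n}$ is at most $2\lvert q(0)\rvert^{-2}$ for all $n$, and tends to $0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
The entries $\xi_{i+j+1}$ are the coefficients of $(\xi(z)-\xi(z'))/(z-z')$. For $\xi=p/q$ we have
\[
q(z)q(z')\frac{\xi(z)-\xi(z')}{z-z'}=q(z')\frac{p(z)-p(z')}{z-z'}-p(z')\frac{q(z)-q(z')}{z-z'}.
\]
Let $T_p=(p_{i-j})$ and $T_q=(q_{i-j})$ be the lower triangular Toeplitz matrices of size $n$. They are contractions, and comparing coefficients gives
\[
T_q\mathsf H_n(\xi)T_q^t=\mathsf H_n(p)T_q^t-\mathsf H_n(q)T_p^t .
\]
Every $n\times n$ matrix satisfies $\lvert\det M\rvert^{1/n}\leq n^{-1/2}\lVert M\rVert_2$, where $\lVert\cdot\rVert_2$ is the Hilbert--Schmidt norm. Therefore
\[
\lvert q(0)\rvert^2\lvert D_n(\xi)\rvert^{1/n}\leq n^{-1/2}\bigl(\lVert\mathsf H_n(p)\rVert_2+\lVert\mathsf H_n(q)\rVert_2\bigr).
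\]
Now $\lVert\mathsf H_n(p)\rVert_2^2\leq\sum_{i<n}\sum_{l>i}\lvert p_l\rvert^2$. As $\sum_l\lvert p_l\rvert^2\leq1$, this is at most $n$ and is $o(n)$. The same holds for $q$.
\end{proof}

\section{A twisted version of Artin's representation}\label{sec:twisted}

Let $K=\Q(x,y)$, and put
\[
\tau(y)=\frac{y-1}{y+1},\qquad N(s)=\begin{pmatrix}1&-s^{-1}\\ s&-1\end{pmatrix},\qquad J=\begin{pmatrix}0&1\\ x&0\end{pmatrix}.
\]
Note that $N(s)^2=0$ and $\tau(-y)=\tau(y)^{-1}$.

\begin{definition}
Define $\rho\colon F\to\SL_2(K)$ by
\[
\rho(x_1)=1+\tau(y)N(1),\quad \rho(x_2)=1+\tau(y)N(-y),\quad \rho(x_3)=1-\tau(-y)N(x).
\]
Let $B_3$ act on $K$ by the substitutions
\[
s_1\colon (x,y)\mapsto(-x/y,\,y),\qquad s_2\colon (x,y)\mapsto(x^2/y,\,x),
\]
and let $G$ act on $K$, and entrywise on matrices, through its quotient $B_3$.
\end{definition}

The action is well defined, since both $s_1s_2s_1$ and $s_2s_1s_2$ send $(x,y)$ to $(x/y^2,-x/y)$. The substitutions preserve $\T^2$ and its Haar measure.

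Write $[u]=u+u^{-1}$ and $t_{ij}=\tr\rho(x_ix_j)$. Multiplying out gives $\rho(\gamma)=\operatorname{diag}(y,y^{-1})$ and
\begin{equation}\label{eq:traces}
\tr\rho(x_i)=2\ \ (i\leq3),\qquad \tr\rho(x_1x_2x_3)=-2,\qquad (t_{12},t_{13},t_{23})=([y],[x],-[x/y]).
\end{equation}
In particular, all traces of $\rho$ lie in $\Z[x^{\pm1},y^{\pm1}]$.

\begin{proposition}\label{prop:cocycle}
The representation $\rho$ extends to a map $\hat\rho\colon G\to\PGL_2(K)$ satisfying $\hat\rho(gh)=\hat\rho(g)\,(g\cdot\hat\rho(h))$. The function
\[
\psi(g)=\int_{\T^2}\log\lVert\hat\rho(g)\rVert
\]
on $G$ is finite, symmetric, subadditive, and conditionally negative definite.
\end{proposition}

\begin{proof}
The matrices $\rho(x_1)$ and $\rho(x_2)$ are unipotent with different fixed lines, so $\rho$ is absolutely irreducible. Composing $\rho$ with $\alpha(s_i)$ does not change the traces of $x_1$, $x_2$, $x_3$, and $x_1x_2x_3$. Using $M+M^{-1}=(\tr M)1$ and \eqref{eq:traces}, we find that it changes $(t_{12},t_{13},t_{23})$ to
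\begin{align*}
(t_{12},\ t_{23},\ -t_{12}t_{23}-t_{13})&=([y],\,-[x/y],\,[x/y^2])&&\text{for }i=1,\\
(t_{13},\ -t_{13}t_{23}-t_{12},\ t_{23})&=([x],\,[x^2/y],\,-[x/y])&&\text{for }i=2.
\end{align*}
These are the traces of $s_i\cdot\rho$. By Section~\ref{sec:traces}, for each $g\in G$ there is therefore a unique $\hat\rho(g)\in\PGL_2(K)$ such that
\[
\rho(gfg^{-1})=\hat\rho(g)\,(g\cdot\rho(f))\,\hat\rho(g)^{-1}\quad\text{for all }f\in F.
\]
Uniqueness gives the cocycle identity and shows that $\hat\rho$ extends $\rho$.

The integral is finite because logarithms of nonzero rational functions are integrable. By the cocycle identity and the invariance of Haar measure,
\[
\psi(g^{-1}h)=\int_{\T^2}\log\lVert\hat\rho(g)^{-1}\hat\rho(h)\rVert .
\]
At almost every point of $\T^2$, the integrand is half the hyperbolic distance between the images of the base point under $\hat\rho(g)$ and $\hat\rho(h)$. The remaining claims follow.
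\end{proof}

\begin{example}\label{ex:gamma}
The matrix $\rho(\gamma)$ is unitary on $\T^2$, so $\psi(\gamma^n)=0$ for all $n$ and $\psi$ is not proper on $F$. On the other hand, $\psi(x_1^n)=\log\lvert n\rvert+O(1)$.
\end{example}

Let $\Lambda\subseteq\partial F$ be the set of limits of sequences in $F$ on which $\psi$ is bounded. It is $G$-invariant, since $\psi$ is subadditive on $G$. Our first theorem says that Example~\ref{ex:gamma} accounts for all of $\Lambda$.

\begin{theorem}\label{thm:limit}
We have $\Lambda=G\cdot\{\gamma^{\infty},\gamma^{-\infty}\}$.
\end{theorem}

We prove Theorem~\ref{thm:limit} in Section~\ref{sec:mahler}. For $g\in\Gamma$, let $\ell(g)$ be the word length of the image of $g$ in $\Gamma/F\simeq\F_2$. Choose a set $\mathcal M$ of representatives for the finite group $\Mod/\Gamma$ that contains the identity.

\begin{theorem}\label{thm:main}
The conditionally negative definite function
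\[
\Psi(g)=\sum_{\mu\in\mathcal M}\bigl(\psi(\mu g\mu^{-1})+\ell(\mu g\mu^{-1})\bigr)
\]
on $\Gamma$ is proper. Consequently, $B_4$ and $\Mod$ have the Haagerup property.
\end{theorem}

We prove Theorem~\ref{thm:main} in Section~\ref{sec:points}.

\begin{question}
Does $B_n$ have the Haagerup property for $n\geq5$? Our argument needs a family of representations that is parametrized by a full torus and preserved by Artin's representation. We do not know a suitable family for $\F_4$.
\end{question}

\section{Estimates via Mahler measures}\label{sec:mahler}

The restriction of $\rho$ to $U$ depends only on $y$, and we denote it by $\sigma_y$. Let $\iota\colon V\to U$ be the isomorphism with $\iota(x_3)=x_1$ and $\iota(x_4)=x_2$. It maps $C$ onto $C$. We have
\begin{equation}\label{eq:V}
\rho(h)=\pm J\,\sigma_{-y}(\iota(h))\,J^{-1}\quad\text{for all }h\in V.
\end{equation}
It suffices to check this for $\gamma$, where it is clear, and for $x_3$, where it follows from $JN(1)J^{-1}=-N(x)$.

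\begin{lemma}\label{lem:vertex}
For $h\in U\setminus C$, the lower left entry of $\sigma_y(h)$ equals $\tau(y)f_h(y)$ for some nonzero $f_h\in\Z[y^{\pm1}]$. Moreover:
\begin{itemize}
\item[(i)] If $h\in Cx_1^{\pm1}C$, then $f_h=\pm y^n$ for some $n$. Otherwise, $\mah(f_h)\geq\log2$.
\item[(ii)] If the reduced word for $h$ in $x_1,x_2$ has a syllable $x_i^n$ with $\lvert n\rvert\geq4$, then $\mah(f_h)\geq\log(\lvert n\rvert-2)$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\sigma_y(x_i^n)=1+n\tau u_i\lambda_i$, where $\tau=\tau(y)$ and
\[
u_1=(1,1)^t,\quad\lambda_1=(1,-1),\qquad u_2=(1,-y)^t,\quad\lambda_2=(1,y^{-1}).
\]
Here $\lambda_iu_i=0$, $\tau\lambda_1u_2=y-1$, and $\tau\lambda_2u_1=1-y^{-1}$. Expanding the product shows that $f_h$ is a sum over the nonempty subsequences of the syllables of $h$ that alternate between $x_1$ and $x_2$. The term of a subsequence is the product of
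\begin{itemize}
\item the exponents of its syllables,
\item a factor $1$ if it starts with $x_1$, or $-y$ if it starts with $x_2$,
\item a factor $y-1$ for each step from $x_1$ to $x_2$, and $1-y^{-1}$ for each step back.
\end{itemize}
Thus $f_h\in\Z[y^{\pm1}]$.

Multiplying $h$ on either side by an element of $C$ multiplies $f_h$ by a power of $y$. Suppose $h$ has at least two syllables. If the first one is $x_1$ or $x_2^{-1}$, or the last one is $x_1^{-1}$ or $x_2$, then multiplication by $\gamma^{\pm1}$ deletes it and changes the adjacent exponent by one. Repeat this as long as possible. An exponent with $\lvert n\rvert\geq4$ changes at most once from each side. If only one syllable $x_i^n$ remains, then $f_h$ is $n$ or $-ny$. The lemma then follows, as $x_2=x_1^{-1}\gamma$.

We may therefore assume that $h$ has at least two syllables and admits no such deletion. The degree of a term is the number of $x_2$-syllables it uses. So the terms of highest degree use all $x_2$-syllables and all $x_1$-syllables between them, while an initial or final $x_1$-syllable is optional. Summing these terms, we find that the coefficient in this degree is, up to sign, the product of all exponents of $h$, except that
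\[
\text{an initial $x_1^n$ contributes $n-1$, and a final $x_1^n$ contributes $n+1$.}
\]
Similarly, the lowest power of $y$ in a term is one minus the number of $x_1$-syllables it uses. The coefficient in the lowest possible degree is, up to sign, the product of all exponents, except that
\[
\text{an initial $x_2^n$ contributes $n+1$, and a final $x_2^n$ contributes $n-1$.}
\]
Both coefficients are nonzero by our assumption on $h$. Every exponent divides one of them, which proves (ii). The first syllable contributes two consecutive nonzero integers to the two coefficients, and one of these has absolute value at least $2$. This proves (i).
\end{proof}

For $h\in U\setminus C$ put $L_h=\sigma_y(h)J$, and for $h\in V\setminus C$ put $L_h=\sigma_{-y}(\iota(h))J$. Then
\[
L_h=\begin{pmatrix}b_hx&a_h\\ d_hx&c_h\end{pmatrix},\qquad a_h,b_h,c_h,d_h\in R,\qquad a_hd_h-b_hc_h=1 .
\]
By Lemma~\ref{lem:vertex} we have $c_h\neq0$, and $\mah(c_h)$ equals $\mah(f_h)$ or $\mah(f_{\iota(h)})$, respectively.

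Given a normal form $g=h_1\dotsm h_r$, define $P,Q\in R[x]$ by
\begin{equation}\label{eq:PQ}
(P,Q)^t=L_{h_1}\dotsm L_{h_r}(0,1)^t .
\end{equation}
The matrix $J$ is unitary on $\T^2$ and $J^2=x$. By \eqref{eq:V}, the product $L_{h_1}\dotsm L_{h_r}$ thus has the same operator norm as $\rho(g)$ on $\T^2$. Hence
\begin{equation}\label{eq:Q0}
\lvert P\rvert,\lvert Q\rvert\leq\lVert\rho(g)\rVert\ \text{ on }\T^2,\qquad Q|_{x=0}=c_{h_1}\dotsm c_{h_r}.
\end{equation}
Jensen's inequality in the variable $x$ now gives
\begin{equation}\label{eq:herman}
\sum_{i=1}^r\mah(c_{h_i})=\mah(Q|_{x=0})\leq\mah(Q)\leq\psi(g),
\end{equation}
and each summand is nonnegative by \eqref{eq:mahler}.

We say that $w\in\partial F$ is \emph{trapped} if it lies in $F\cdot\partial U\cup F\cdot\partial V$. We say that $w$ is \emph{straight} if its reduced word in the basis $x_1,\gamma,x_3$ is
\begin{equation}\label{eq:straight}
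w=h_1h_2h_3\dotsm,\qquad h_i=\begin{cases}\gamma^{m_i}x_1^{\pm1}&\text{for odd }i,\\ \gamma^{m_i}x_3^{\pm1}&\text{for even }i,\end{cases}
\end{equation}
for some integers $m_i$, which we call its \emph{twists}.

\begin{lemma}\label{lem:dichotomy}
Let $w\in\Lambda$.
\begin{itemize}
\item[(i)] The point $w$ is not of the form $fx_i^{\pm\infty}$ with $f\in F$ and $1\leq i\leq4$.
\item[(ii)] Either $w$ is trapped, or $fw$ is straight for some $f\in F$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $g_k\to w$ with $\psi(g_k)$ bounded.

(i) We may assume $f=e$. Suppose $i\leq2$, and use $F=U*\langle x_3\rangle$. For large $k$, the longest prefix of $g_k$ in the letters $x_1,x_2$ is the first factor of a normal form of $g_k$. It begins with a syllable whose length tends to infinity. This contradicts Lemma~\ref{lem:vertex}(ii) and \eqref{eq:herman}. For $i\geq3$, use $F=V*\langle x_1\rangle$ instead.

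(ii) If $w$ is not trapped, its word in $x_1,\gamma,x_3$ contains infinitely many letters $x_1^{\pm1}$ and infinitely many letters $x_3^{\pm1}$. Cut the word after each such letter for which the next such letter is of the other kind. This gives $w=h_1h_2\dotsm$ with factors alternately in $U\setminus C$ and $V\setminus C$. For fixed $n$ and large $k$, the element $g_k$ has a normal form beginning with $h_1\dotsm h_n$. So $\sum_i\mah(c_{h_i})<\infty$ by \eqref{eq:herman}. By Lemma~\ref{lem:vertex}(i), all but finitely many $h_i$ lie in $Cx_1^{\pm1}C$ or $Cx_3^{\pm1}C$. None of them ends with $\gamma^{\pm1}$, so a tail of $w$ is straight.
\end{proof}

To bound the twists we use a Euclidean picture. Let $F$ act on $\R^2$, with coordinates $(X,Y)$, by letting $x_1,x_2,x_3,x_4$ be the half turns about $(0,0)$, $(0,1)$, $(1,1)$, $(1,0)$. Denote this action by $E$. Then $U$ preserves the line $X=0$, $V$ preserves the line $X=1$, and $\gamma$ is a nontrivial vertical translation. The affine maps
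\[
\Phi_{s_1}(X,Y)=(X,\,Y-X+1),\qquad\Phi_{s_2}(X,Y)=(X+Y,\,Y)
\]
satisfy $E(\alpha(s_i)f)=\Phi_{s_i}E(f)\Phi_{s_i}^{-1}$. By composition we get such a map $\Phi_\beta$ for every $\beta\in B_3$, and the linear parts of these maps exhaust $\SL_2(\Z)$.

\begin{lemma}\label{lem:twists}
The $G$-orbit of every $w\in\Lambda$ contains a straight point with bounded twists.
\end{lemma}

\begin{proof}
Let $w_n$ be the prefixes of $w$ in some basis, fix $o\in\R^2$, and put $v_n=E(w_n)o$. Let $\Dir(w)$ be the set of unit vectors that are limits of directions of vectors $v_{n'}-v_n$ with $n<n'$ and $\lvert v_{n'}-v_n\rvert\to\infty$. This set is nonempty exactly when $(v_n)$ is unbounded. It does not depend on $o$. It does not depend on the basis either, because the prefixes in two bases stay at bounded distance from each other after a monotone reparametrization. It follows that $\Dir(fw)=\pm\Dir(w)$ for $f\in F$, and that $\Dir(\beta w)$ is the normalized image of $\Dir(w)$ under the linear part of $\Phi_\beta$.

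If $w$ is trapped, then $\Dir(w)$ contains only vertical vectors. If $w$ is straight and $o=(\frac12,0)$, then
\begin{equation}\label{eq:drift}
E(h_1\dotsm h_n\gamma^j)o\ \text{ has first coordinate }\tfrac12-n\ \text{ for all $n$ and $j$}.
\end{equation}
In this case $\Dir(w)$ is nonempty and lies in the half plane $X\leq0$, and it contains a vertical vector if the twists are unbounded.

Now let $w\in\Lambda$. We claim that $\Dir(w)$ is nonempty. The automorphism $\alpha(s_1s_2)$ maps $U$ to $\langle x_2,x_3\rangle$ and $V$ to $\langle x_4,x_1\rangle$. Suppose that both $w$ and $(s_1s_2)^{-1}w$ are trapped. Then $w$ lies in both $F\cdot\partial\langle x_i,x_j\rangle$ and $F\cdot\partial\langle x_j,x_l\rangle$ for some distinct $i,j,l$. In the basis $x_i,x_j,x_l$, the word $w$ then eventually uses only the letter $x_j$, contrary to Lemma~\ref{lem:dichotomy}(i). So the orbit of $w$ contains a straight point, and the claim follows.

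Every rational line through the origin is mapped to the vertical axis by the linear part of some $\Phi_\beta$. Applying Lemma~\ref{lem:dichotomy}(ii) to $\beta w$, we see that $\Dir(w)$ lies in one of the two closed half planes bounded by that line. Any two distinct unit vectors are strictly separated by a rational line through the origin, so $\Dir(w)$ is a single vector. Choose $\beta$ such that $\Dir(\beta w)$ is not vertical. Then $\beta w$ is not trapped, so some $f\beta w$ is straight, and its twists are bounded.
\end{proof}

\begin{lemma}\label{lem:periodic}
Let $w\in\Lambda$ be straight with bounded twists. Then there are even integers $n<n'$ such that $w=h_1\dotsm h_nu^\infty$ with $u=h_{n+1}\dotsm h_{n'}$, and $\lvert\tr\rho(u)\rvert\leq2$ on $\T^2$.
\end{lemma}

\begin{proof}
We attach a power series to $w$, show that it is rational, and deduce periodicity from this.

The matrix $L_h$ acts on $\Q(y)[[x]]$ as the fractional linear map
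\[
L_h(\zeta)=\frac{a_h+b_hx\zeta}{c_h+d_hx\zeta}.
\]
If $\zeta\equiv\zeta'$ modulo $x^j$, then $L_h(\zeta)\equiv L_h(\zeta')$ modulo $x^{j+1}$. With $h_i$ as in \eqref{eq:straight}, we can therefore define the $x$-adic limits
\[
\xi^{(n)}=\lim_{r\to\infty}L_{h_{n+1}}\dotsm L_{h_r}(0),\qquad\xi=\xi^{(0)}.
\]
Each $c_{h_i}$ is a unit of $R$ by Lemma~\ref{lem:vertex}(i). Thus $\xi\in R[[x]]$, and $D_n(\xi)\in R$ for all $n$.

Let $g_k\to w$ with $\psi(g_k)$ bounded, and let $P_k,Q_k$ be given by \eqref{eq:PQ} for $g_k$. We choose the normal forms so that, for each $n$, they begin with $h_1\dotsm h_n$ for all large $k$. Then each coefficient of $P_k/Q_k\in\Q(y)[[x]]$ eventually agrees with that of $\xi$. For transcendental $y\in\T$ set
\[
\theta_k(y)=\int_\T\log\lVert\rho(g_k)\rVert\,dx-\log\lvert Q_k(0,y)\rvert .
\]
This is nonnegative by \eqref{eq:Q0} and Jensen's inequality, and $\int_\T\theta_k\leq\psi(g_k)$ by \eqref{eq:mahler}. By Fatou's lemma, $\theta=\liminf_k\theta_k$ is integrable.

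Fix a transcendental $y\in\T$ with $\theta(y)<\infty$. Let $O_k$ be an outer function of $x$ whose modulus on $\T$ is $\lVert\rho(g_k)\rVert$. Then $P_k/O_k$ and $Q_k/O_k$ are bounded by $1$ on the unit disc, and the latter has modulus $e^{-\theta_k(y)}$ at $0$. By Montel's theorem, a subsequence converges locally uniformly to a pair $p,q$ with $\lvert q(0)\rvert=e^{-\theta(y)}$. The Taylor series of $p/q$ is $\xi$ with its coefficients evaluated at $y$. By Lemma~\ref{lem:hankel},
\[
\tfrac1n\log\lvert D_n(\xi)(y)\rvert\leq\log2+2\theta(y)\qquad\text{and}\qquad\tfrac1n\log\lvert D_n(\xi)(y)\rvert\to-\infty .
\]
This holds for almost every $y$, and the upper bound is integrable. If $D_n(\xi)\neq0$ for infinitely many $n$, then Fatou's lemma gives $\frac1n\mah(D_n(\xi))\to-\infty$ along these $n$, contradicting \eqref{eq:mahler}. By Kronecker's criterion, $\xi$ is a rational function of $x$ over $\Q(y)$.

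Write $\xi=A/B$ with $A,B\in\Q(y)[x]$ of degree at most $d$ and $B(0)\neq0$. With $h=h_1$ we have
\[
\xi^{(1)}=L_h^{-1}(\xi)=\frac{a_hB-c_hA}{x(d_hA-b_hB)} .
\]
The numerator is divisible by $x$, because $\xi$ has constant term $a_h/c_h$. So $\xi^{(1)}$ is again a quotient of polynomials of degree at most $d$, and by induction so is every $\xi^{(n)}$. Such a series is determined by its class modulo $x^{2d+1}$. For $\xi^{(n)}$ this class depends only on $h_{n+1},\dotsc,h_{n+2d+1}$. The $h_i$ range over a finite set since the twists are bounded. Hence $\xi^{(n)}=\xi^{(n')}$ for some even $n<n'$.

If $h,h'\in U\setminus C$ satisfy $a_h/c_h=a_{h'}/c_{h'}$, then $\sigma_y(h^{-1}h')$ is upper triangular, so $hC=h'C$ by Lemma~\ref{lem:vertex}. The same holds in $V$. Distinct elements of the form allowed in \eqref{eq:straight} lie in distinct left cosets of $C$. Comparing constant terms therefore gives $h_{n+1}=h_{n'+1}$, and then $\xi^{(n+1)}=\xi^{(n'+1)}$. By induction, $w=h_1\dotsm h_nu^\infty$ with $u=h_{n+1}\dotsm h_{n'}$.

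Finally, $\rho(u)$ is a scalar multiple of $L_{h_{n+1}}\dotsm L_{h_{n'}}$ by \eqref{eq:V}. So it has the eigenvector $(\xi^{(n)},1)^t\in K^2$, and its eigenvalues $\lambda^{\pm1}$ lie in $K$. They are integral over $\Z[x^{\pm1},y^{\pm1}]$, since this ring contains $\tr\rho(u)$. The ring is integrally closed, so $\lambda$ is one of its units, that is, $\lambda=\pm x^iy^j$. Thus $\lvert\tr\rho(u)\rvert\leq2$ on $\T^2$.
\end{proof}

\begin{proof}[\textbf{\textup{Proof of Theorem~\ref{thm:limit}}}]
One inclusion follows from Example~\ref{ex:gamma}. For the other, let $w\in\Lambda$. By Lemmas~\ref{lem:twists} and~\ref{lem:periodic}, we may assume that $w=u^\infty$, where $\lvert\tr\rho(u)\rvert\leq2$ on $\T^2$ and $E(u)$ is a translation by a vector in $\Z^2$. Replacing $u$ by $\alpha(\beta)(u)$ preserves both properties, since $\tr\rho(\alpha(\beta)u)=\beta\cdot\tr\rho(u)$. We may therefore assume that the translation is vertical. By \eqref{eq:drift}, no $fw$ is then straight, so $w$ is trapped. After conjugation, $u$ lies in $U$ or in $V$. In view of \eqref{eq:V} the two cases are alike, and we assume $u\in U$.

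By Lemma~\ref{lem:dichotomy}(i), $u$ is not conjugate to a power of $x_1$ or $x_2$. So we may take $u=x_1^{k_1}x_2^{l_1}\dotsm x_1^{k_r}x_2^{l_r}$ with $r\geq1$ and nonzero exponents. Put $z=[y]-2$. The pair $\sigma_y(x_1),\sigma_y(x_2)$ is conjugate to the pair
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right),\left(\begin{smallmatrix}1&0\\z&1\end{smallmatrix}\right)$, so
\[
\tr\sigma_y(u)=2+\Bigl(\sum k_i\Bigr)\Bigl(\sum l_i\Bigr)z+O(z^2)
\]
is a polynomial in $z$ of degree $r$ with leading coefficient $\prod k_il_i$. It is bounded by $2$ on the interval $[-4,0]$. By Chebyshev's extremal theorem, a monic polynomial of degree $r$ has supremum norm at least $2$ on this interval, with equality only for $[y^r]=2+r^2z+O(z^2)$. Hence all exponents are $\pm1$ and $(\sum k_i)(\sum l_i)=r^2$. The exponents are then all equal, and $u$ is conjugate to $\gamma^{\pm r}$.
\end{proof}

\section{Changing the marked point}\label{sec:points}

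Give each $\Sigma_j$ a complete hyperbolic metric of finite area. Fix a lift $\tilde p_j$ of $p_j$ to the universal cover, and let $S_j$ be the circle at infinity. For an arc $\delta$ with an endpoint at $p_j$, the lift starting at $\tilde p_j$ ends at a cusp $e_j(\delta)\in S_j$. The stabilizer of this cusp in $\Pi_j$ is generated by $t_\delta$. Since $t_\delta$ determines $\delta$, the map $e_j$ is a $\Pi_j$-equivariant bijection from the arcs at $p_j$ to the cusps. By \cite{Floyd}, the orbit map $g\mapsto g\tilde p_j$ extends continuously to a map $\partial\Pi_j\to S_j$, and the preimage of $e_j(\delta)$ is $\{t_\delta^{\pm\infty}\}$.

We also fix a complete hyperbolic metric of finite area on the sphere with all five points removed, and represent arcs by geodesics for this metric. The arcs at $p_j$ leave $p_j$ in a definite cyclic order. The next lemma is presumably known.

\begin{lemma}\label{lem:order}
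The map $e_j$ carries this cyclic order to the cyclic order of $S_j$.
\end{lemma}

\begin{proof}
The two orders agree on any three arcs with disjoint interiors, because their lifts meet only at $\tilde p_j$.

Take an ideal triangulation of $\Sigma_j$ and lift it to the universal cover. Given a lifted triangle, choose an isotopy of $\Sigma_j$ whose lift moves $\tilde p_j$ into the interior of the triangle. Join the new position to the three vertices, project to $\Sigma_j$, and undo the isotopy. This shows that the three vertices are the images under $e_j$ of arcs with disjoint interiors. So the orders agree on the vertices of every triangle.

Every finite set of cusps is contained in the vertex set of a polygon built by attaching these triangles one at a time along boundary edges. At each step both orders insert the new vertex between the same two consecutive old vertices. So the orders agree on the polygon by induction.
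\end{proof}

\begin{lemma}\label{lem:switch}
Suppose that $g_k\in F$ converges to $\gamma^\infty$ or $\gamma^{-\infty}$. Then there is $1\leq j\leq4$ such that, along a subsequence, the points $e_j(g_k\varepsilon_j)$ converge to a cusp in $S_j$ and are different from it.
\end{lemma}

\begin{proof}
We may assume that each $g_k$ lies in $C$ or has a normal form beginning in $U$. Otherwise, pass to a subsequence and interchange the roles of $p_1,p_2$ and $p_3,p_4$. We will show that $e_j(g_k\varepsilon_j)\to e_j(\eta)$ along a subsequence for $j=1$ or $j=2$. This suffices, because $g_k\varepsilon_j$ has an endpoint at $p_0$ and $\eta$ does not.

Put $T=s_1^2$ and $\kappa_n=s_1^n\varepsilon_1$ for $n\in\Z$. Then $\kappa_1=\varepsilon_2$, and $T=t_\eta^{\pm1}$ is a parabolic element of both $\Pi_1$ and $\Pi_2$. Let $\Delta_n$ be the ideal triangle with vertices $p_0,p_1,p_2$ and sides $\kappa_n,\kappa_{n+1},\eta$. By Lemma~\ref{lem:order}, the arcs that leave $p_0$ through the interior of $\Delta_n$ are those whose image under $e_0$ lies in a certain open interval $I_n\subseteq S_0$ with endpoints $e_0(\kappa_n)$ and $e_0(\kappa_{n+1})$. These intervals are consecutive and avoid $e_0(\varepsilon_3)$. Since $\alpha(T)$ acts on $U$ as conjugation by $\gamma^{-1}$, we have $I_{n+2}=\gamma^{-1}I_n$. Hence their closures fill one of the two open intervals between the fixed points of $\gamma$. Call this interval $I$.

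The points $e_0(\varepsilon_1)$ and $e_0(\varepsilon_2)$ are the ends of a geodesic $\tilde\eta$, which is a lift of the simple geodesic in $\Sigma_0$ homotopic to $\eta$. The endpoints of each $I_n$ are also the ends of such a lift. The Bass--Serre tree of $U*_CV$ is dual to the translates of the axis of $\gamma$. By our assumption on $g_k$, the geodesic $g_k\tilde\eta$ thus lies on the same side of the axis as $\tilde\eta$, and both its ends $e_0(g_k\varepsilon_1)$ and $e_0(g_k\varepsilon_2)$ lie in $I$. The geodesics $g_k\tilde\eta$ leave every compact set and have constant distance from $g_k\tilde p_0$. Therefore both ends converge to a fixed point of $\gamma$.

Suppose first that, for some $j\in\{1,2\}$ and infinitely many $k$, the arc $g_k\varepsilon_j$ is one of the $\kappa_n$. Then $g_k\varepsilon_j=T^{m_k}\varepsilon_j$ with $\lvert m_k\rvert\to\infty$, and $e_j(g_k\varepsilon_j)=T^{m_k}e_j(\varepsilon_j)\to e_j(\eta)$.

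Otherwise, for large $k$, the two ends of $g_k\tilde\eta$ lie in the same open interval $I_{n_k}$, because lifts of a simple geodesic do not cross. Passing to a subsequence, we can write $n_k=n+2m_k$, where $n$ is fixed and $m_k$ tends to $+\infty$ or to $-\infty$. For both $j=1$ and $j=2$, the arc $g_k\varepsilon_j$ begins by crossing $\Delta_{n_k}$ from $p_0$ to the opposite side. It cannot also end by crossing $\Delta_{n_k}$ from a side to the opposite vertex $p_j$, since these two segments would intersect.

Let $W_j\subseteq S_j$ be the open interval that corresponds under Lemma~\ref{lem:order} to the corner of $\Delta_n$ at $p_j$. One of its endpoints is $e_j(\eta)$. We have just shown that
\[
e_j(g_k\varepsilon_j)\notin T^{m_k}W_j\quad\text{for }j=1,2 .
\]
Identify each oriented line $S_j\setminus\{e_j(\eta)\}$ with $\R$ so that $T$ acts by translation. The direction of translation is the same for $j=1$ and $j=2$, since the half twist $s_1$ preserves orientation, commutes with $T$, and interchanges $p_1$ and $p_2$. However, $\Delta_n$ lies to the left of $\eta$ as seen from one endpoint of $\eta$, and to the right as seen from the other. So $\R\setminus W_j$ is a half line that is bounded below for one value of $j$ and bounded above for the other. For one of the two values, the half lines $T^{m_k}(\R\setminus W_j)$ leave every compact subset of $\R$. For that $j$ we get $e_j(g_k\varepsilon_j)\to e_j(\eta)$.
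\end{proof}

\begin{proof}[\textbf{\textup{Proof of Theorem~\ref{thm:main}}}]
The function $\Psi$ is conditionally negative definite by Proposition~\ref{prop:cocycle} and \cite{Haagerup}. Call a subset of $\Gamma$ \emph{bounded} if $\Psi$ is bounded on it. Since $\psi$ and $\ell$ are symmetric and subadditive, products and inverses of bounded sets are bounded. As $\mathcal M$ represents all of $\Mod/\Gamma$, it follows that the conjugate of a bounded set by a fixed element of $\Mod$ is bounded.

Suppose there is an infinite bounded set. It meets only finitely many cosets of $F$, because $\Psi\geq\ell$. After a translation we obtain a bounded sequence $(g_k)$ in $F$ that converges in $\partial F$. By Theorem~\ref{thm:limit}, we may assume after a conjugation that the limit is $\gamma^{\pm\infty}$.

Apply Lemma~\ref{lem:switch}, and let $e_j(\delta)$ be the limiting cusp. The elements
\[
t_k=g_kx_jg_k^{-1}=t_{g_k\varepsilon_j}
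\]
form a bounded set and lie in $\Pi_j$. Their fixed points $e_j(g_k\varepsilon_j)$ converge to $e_j(\delta)$ and differ from it, so we may assume that the $t_k$ are distinct. Pass to a subsequence along which $t_k$ and $t_k^{-1}$ converge in $\partial\Pi_j$, and let $a$ and $b$ be the images of the two limits in $S_j$. Then $t_k\to a$ uniformly on compact subsets of $S_j\setminus\{b\}$, so the limit $e_j(\delta)$ of the fixed points is $a$ or $b$. After replacing $t_k$ by $t_k^{-1}$ if necessary, we have $t_k\to t_\delta^{\pm\infty}$ in $\partial\Pi_j$.

Choose $\mu\in\Mod$ with $\mu(p_j)=p_0$. Then $(\mu t_k\mu^{-1})$ is a bounded sequence in $F$ that converges to $t_{\mu\delta}^{\pm\infty}$. Since $\mu\delta$ is an arc at $p_0$, the twist $t_{\mu\delta}$ is conjugate in $F$ to one of $x_1,\dotsc,x_4$. This contradicts Lemma~\ref{lem:dichotomy}(i).

Hence $\Psi$ is proper and $\Gamma$ has the Haagerup property. The group $\Gamma$ has finite index in $\Mod$, and $\Gamma\times\Z\simeq P_4$ has finite index in $B_4$, so these groups have the property too.
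\end{proof}

\section{Related groups and operator algebras}\label{sec:related}

\begin{corollary}\label{cor:aut}
The group $\Aut\F_2$ and the Artin groups of Coxeter types $\mathsf A_3$, $\mathsf B_3$, $\tilde{\mathsf A}_2$, and $\tilde{\mathsf C}_2$ have the Haagerup property.
\end{corollary}

\begin{proof}
The group $\Gamma$ has finite index in $B_4/Z(B_4)$, which is isomorphic to a subgroup of index two in $\Aut\F_2$ \cite{DFG}. The Artin groups of types $\mathsf A_3$ and $\mathsf B_3$ are $B_4$ and its subgroup $G$. Those of types $\tilde{\mathsf A}_2$ and $\tilde{\mathsf C}_2$ embed in $\Mod$ \cite{CC}.
\end{proof}

The next result fails with $\Z^2$ in place of $\F_2$.

\begin{corollary}
Let $1\to\F_2\to H\to Q\to1$ be an exact sequence of countable groups. If $Q$ has the Haagerup property, then so does $H$. In particular, every semidirect product $\F_2\rtimes\F_n$ has the Haagerup property.
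\end{corollary}

\begin{proof}
Conjugation and the quotient map define a homomorphism $H\to\Aut\F_2\times Q$. Its kernel is the center of $\F_2$, which is trivial. Now apply Corollary~\ref{cor:aut}.
\end{proof}

\begin{remark}
All the groups in this section are $K$-amenable by Tu's theorem \cite{Tu}, so their full and reduced $C^*$-algebras have the same $K$-theory. Their group von~Neumann algebras have the Haagerup approximation property, see \cite[Chapter~1]{CCJJV}.
\end{remark}

\end{document}
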